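\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The error term in the count of elliptic curves with square-free $\Delta$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L07, 11D45, 11N32}
\maketitle

{\bf Abstract:} We count the curves $y^2=x^3+Ax+B$ with $|A|\le X^4$, $|B|\le X^6$ and $\Delta=4A^3+27B^2$ square-free, with error term $O(X^{6+\ve})$. No hypothesis and no smoothing is needed, and the exponent $6$ is best possible. A zero-free half-plane for Dirichlet $L$-functions yields an explicit oscillating second term. For the smoothed count under the Riemann Hypothesis for Dirichlet $L$-functions, we lower Baier's exponent $7-5/27$ to $28/5$.\\

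{\bf Keywords:} elliptic curves, square-free discriminants, cubic rings, exponential sums

\section{Main results}
For integers $A,B$ put $\Delta_{A,B}=4A^3+27B^2$. When this is non-zero,
$$E_{A,B}:\quad y^2=x^3+Ax+B$$
is an elliptic curve of discriminant $-16\Delta_{A,B}$ and height $\max\{|A|^{1/4},|B|^{1/6}\}$. Fix a Schwartz function $\Gamma$ with $\hat\Gamma(0)=1$. With $\mu(0)=0$ and $\mu(-n)=\mu(n)$, we study
$$
S(X):=\sum_{|A|\le X^4}\sum_{|B|\le X^6}\mu^2(\Delta_{A,B}),\qquad
S_\Gamma(X):=\sum_{A,B\in\Z}\Gamma\Big(\frac{A}{X^4}\Big)\Gamma\Big(\frac{B}{X^6}\Big)\mu^2(\Delta_{A,B}).
$$
Set
$$\fc:=\frac13\prod_{p>3}\Big(1-\frac{2p-1}{p^3}\Big).$$
Wong \cite{Wo} evaluated $S(X)$ with a logarithmic saving. The best estimates in the literature, as far as we know, are due to Baier and Browning \cite{BB} and to Baier \cite{Ba}, respectively.

\begin{theorem}[\cite{BB}, \cite{Ba}]
We have $S(X)=4\fc X^{10}+O(X^{7+\ve})$. Under the Riemann Hypothesis for Dirichlet $L$-functions, $S_\Gamma(X)=\fc X^{10}+O(X^{7-5/27+\ve})$.
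\end{theorem}

Call $\sigma\in[0,1/4]$ \emph{admissible} if, for every $\ve>0$ and uniformly in $\alpha\in\R$,
\begin{equation}\label{adm}
\sum_{n\le x}\mu(n)e(\alpha n)\ll x^{1-\sigma+\ve}.
\end{equation}
The value $\sigma=0$ is trivially admissible. By Baker and Harman \cite{BH}, $\sigma=1/4$ is admissible under the Riemann Hypothesis for Dirichlet $L$-functions, and $\sigma=1/16$ is admissible if these functions have no zeros in $\Re s>7/8$. This half-plane is the main result of the preprint \cite{OA}. A proof of the full hypothesis has been announced by Alp\"oge and Claude; see the accounts \cite{Bn,Li}. These works enter only through \eqref{adm}, and our results for $\sigma=0$ do not depend on them.

\begin{theorem}\label{smooth}
If $\sigma$ is admissible, then for any $\ve>0$,
$$S_\Gamma(X)=\fc X^{10}+O\big(X^{6-2\sigma/(1+\sigma)+\ve}\big).$$
In particular, the error term is $O(X^{6+\ve})$ unconditionally, and it is $O(X^{28/5+\ve})$ under the Riemann Hypothesis for Dirichlet $L$-functions.
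\end{theorem}

We do not claim that $28/5$ is the true exponent. For the sharp cut-off we do determine the true exponent, and also the next term. Define
$$
\fd(A):=\prod_p\Big(1-\frac{\sharp\{B\bmod p^2: p^2\mid\Delta_{A,B}\}}{p^2}\Big),\qquad R(Y):=\sum_{|A|\le Y}\fd(A)-2\fc Y.
$$

\begin{theorem}\label{sharp}
{\rm (i)} Unconditionally, for any $\ve>0$,
$$S(X)=4\fc X^{10}+O(X^{6+\ve}),$$
and the error term is not $o(X^6)$.

{\rm (ii)} If $\sigma$ is admissible, then
$$S(X)=4\fc X^{10}+2X^6R(X^4)+O\big(X^{6-\sigma/30+\ve}\big).$$
The function $R(Y)$ is unbounded, and $R(Y)\ll\log Y$ for $Y\ge2$.
\end{theorem}

Thus, as soon as some $\sigma>0$ is admissible, $S(X)-4\fc X^{10}$ is $O(X^6\log X)$ but not $O(X^6)$.

Here is an outline of the proofs. We have to count pairs $(A,B)$ with $k^2\mid\Delta_{A,B}$ for $k$ of size $K$. For large $K$ we regard a root of $x^3+Ax+B$ as a lattice point in a cubic ring of small discriminant. This rests on the Davenport--Heilbronn maximality criterion, and the idea has been used for related tail estimates by Bhargava, Shankar and Wang \cite{BSW} and by Shankar, Shankar and Wang \cite{SSW}. It gives the expected bound $X^{10+\ve}/K$, in place of the bound $X^{16+\ve}/K^2$ used in \cite{BB,Ba}.

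For smaller $K$ we use three Poisson summations and a reciprocity step. This transformation comes from \cite{BB}. The observation that the resulting phases are linear in $k$, so that $\mu(k)$ produces cancellation, comes from \cite{Ba}. We give an exact form of the transformation which is free of coprimality conditions and can handle sharp cut-offs. The two methods meet at $K=X^4$ and give the exponent $6$.

To reach $28/5$ we estimate the mean square over $k$. This requires a bound for the number of close pairs of frequencies. The main new point is that these pairs give rational points on elliptic curves with a rational $2$-torsion point, which are scarce by a theorem of Naccarato \cite{Na}.

Throughout, $X$ is large and $\ve>0$ is arbitrarily small, not necessarily the same at each occurrence. Implied constants may depend on $\ve$, $\sigma$ and $\Gamma$. We write $n\sim N$ for $N\le n<2N$, put $\hat v(\xi)=\int v(x)e(-x\xi)\,dx$, and call a quantity negligible if it is $O(X^{-100})$.

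\section{Reduction to cubic congruences}
Write $\Delta=\Delta_{A,B}$ and $f(t)=t^3+At+B$. For square-free $k$ coprime to $6$, let
$$
\rho_k(A,B):=\sharp\{r\bmod k:\ k\mid f'(r),\ k^2\mid f(r)\},\qquad \nu_k(A):=\sharp\{r\bmod k:\ k\mid f'(r)\}.
$$
Both are well defined and multiplicative in $k$, and $\rho_k\in\{0,1\}$. The residue $r$ is counted by $\rho_k$ precisely when
\begin{equation}\label{param}
A=-3r^2+kc,\qquad B=2r^3-kcr+k^2d\qquad\text{with } c,d\in\Z.
\end{equation}

Let $p>3$. If $p\mid A$, then $p^2\mid\Delta$ is equivalent to $p\mid B$, and $\rho_p=1$ is equivalent to $p^2\mid B$. If $p\nmid A$ and $p\mid\Delta$, then $f$ has a double root $r\not\equiv0$ modulo $p$, and $\Delta\equiv4(3r)^3f(r)\bmod p^2$. Hence in all cases
$$\one_{p^2\nmid\Delta}=1-\one_{p|A,\,p|B}+\one_{p|A,\,p^2|B}-\rho_p(A,B).$$
Moreover, $4\nmid\Delta$ if and only if $2\nmid B$, and $9\nmid\Delta$ if and only if $3\nmid A$. These two conditions force $AB\Delta\ne0$.

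From now on $h,j,k$ are positive integers such that $hjk$ is square-free and coprime to $6$. For a weight $W=v_1\otimes v_2$, by which we mean $W(A,B)=v_1(A/X^4)v_2(B/X^6)$, put
$$
N_{h,j,k}(W):=\sum_{\substack{3\nmid A\\ hj|A}}\ \sum_{\substack{2\nmid B\\ hj^2|B}}\rho_k(A,B)W(A,B),\qquad
N^0_{h,j,k}(W):=\sum_{\substack{3\nmid A\\ hj|A}}\frac{\nu_k(A)}{2hj^2k^2}\int_\R W(A,B)\,dB.
$$
The local identities above give
\begin{equation}\label{dA}
\fd(A)=\one_{3\nmid A}\sum_{h,j,k}\frac{\mu(h)\mu(k)}{2hj^2k^2}\,\one_{hj|A}\,\nu_k(A)
\end{equation}
and
\begin{equation}\label{split}
\sum_{A,B}W(A,B)\mu^2(\Delta)=X^6\hat v_2(0)\sum_Av_1\Big(\frac A{X^4}\Big)\fd(A)+\sum_{H,J,K}E(W).
\end{equation}
Here $H,J,K\ge1$ run over powers of $2$, and
$$E(W):=\sum_{h\sim H}\sum_{j\sim J}\sum_{k\sim K}\mu(h)\mu(k)\big(N_{h,j,k}(W)-N^0_{h,j,k}(W)\big).$$
We write $N(W)$ and $N^0(W)$ for the sums of $N_{h,j,k}(W)$ and $N^0_{h,j,k}(W)$ over the same ranges, without signs, and we set
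$$L:=HJ^2K.$$

Let $\chi$ be the characteristic function of $[-1,1]$, and let $W$ be $\chi\otimes\chi$ or $\Gamma\otimes\Gamma$. Each $A\ne0$ allows only $O(|A|^\ve)$ pairs $(h,j)$, and $\nu_k(A)\ll k^\ve$. Hence
\begin{equation}\label{N0}
N^0(|W|)\ll (XL)^\ve X^{10}/L.
\end{equation}
Since $L\le|\Delta|$ in every term of $N(W)$, the blocks with $L>X^{200}$ are negligible in total. It remains to bound $E(W)$ in each of the other $O(\log^3X)$ blocks. For given $A$ and $r$, the variable $B$ runs through one residue class modulo $2hj^2k^2$. Replacing this sum by an integral costs $O(|v_1(A/X^4)|)$, so
\begin{equation}\label{smallK}
E(W)\ll X^{4+\ve}K.
\end{equation}

\section{Evaluation of the main term}
We first note that \eqref{adm} implies
\begin{equation}\label{coprime}
\sum_{\substack{k\le x\\(k,n)=1}}\mu(k)e(\alpha k)=\sum_{d|n^\infty}\sum_{k\le x/d}\mu(k)e(\alpha dk)\ll(xn)^\ve x^{1-\sigma}.
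\end{equation}

\begin{lemma}\label{mainterm}
The function $R(Y)$ is unbounded and $O(\log Y)$. If $\sigma$ is admissible, then
$$\sum_A\Gamma(A/X^4)\fd(A)=\fc X^4+O(X^{-2\sigma+\ve}).$$
\end{lemma}

\begin{proof}
Let $v$ be $\chi$ or $\Gamma$. Inserting $\nu_k(A)=\sum_{d|k}\big(\frac{-3A}{d}\big)$ into \eqref{dA}, we get
$$
\sum_Av\Big(\frac AY\Big)\fd(A)=\fc\,\hat v(0)Y+\sum_{h,j,k}\frac{\mu(h)\mu(k)}{2hj^2k^2}\sum_{d|k}\Big(\frac{-3hj}{d}\Big)F_d\Big(\frac Y{hj}\Big),
$$
where
$$F_d(y):=\sum_{3\nmid n}\Big(\frac nd\Big)v\Big(\frac ny\Big)-\frac23\,\hat v(0)\,y\,\one_{d=1}.$$
Clearly $F_d(y)\ll y$. For $v=\chi$, the P\'olya--Vinogradov inequality also gives $F_d(y)\ll d^{1/2+\ve}$. Therefore $R(Y)\ll\sum_hh^{-1}\min(1,Y/h)\ll\log Y$.

For $v=\Gamma$ and $Y=X^4$, the terms with $h>X^5$ contribute $O(X^{-1})$. Poisson summation modulo $3d$ gives
$$|F_d(y)|+|yF_d'(y)|\ll d^{1/2}(1+y/d)^{-1}\ll d^{1/2}(d/y)^{\sigma/2}.$$
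Expanding the Jacobi symbol into additive characters and using \eqref{coprime}, we find
$$\sum_{\substack{h\le x\\(h,6jk)=1}}\mu(h)\Big(\frac hd\Big)\ll(xjk)^\ve\min\big(x,d^{1/2}x^{1-\sigma}\big)\le(xjk)^\ve d^{1/4}x^{1-\sigma/2}.$$
By partial summation, each dyadic range of $h\le X^5$ contributes
$$\ll X^{-2\sigma+\ve}\sum_{j,k}j^{-2+\sigma/2+\ve}k^{-5/4+\sigma/2+\ve}\ll X^{-2\sigma+\ve}.$$

Finally, $\fd(A)\le\frac12\prod_{3<p|A}(1-1/p)$. Given $\ell$, the Chinese Remainder Theorem therefore provides $Y\in\mathbb N$ with $\fd(\pm(Y+i))\le\fc/2$ for $1\le i\le\ell$. Then $R(Y+\ell)-R(Y)\le-\fc\ell$, so $R$ is unbounded.
\end{proof}

\section{Estimation for large moduli}
We use the following form of the Davenport--Heilbronn uniformity estimate (see \cite[\S3]{BBP} and \cite[\S4]{BTT}). For square-free $n$, the number of isomorphism classes of cubic rings, reducible or not, whose discriminant $D$ satisfies $0<|D|\le Y$ and $n^2\mid D$ is
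\begin{equation}\label{DH}
O(Yn^{-2+\ve}).
\end{equation}

Suppose that $\Delta\neq0$, $A\ll X^4$, $B\ll X^6$ and $\rho_n(A,B)=1$. Let $r,c,d$ be as in \eqref{param}, with $n$ in place of $k$, and let $\zeta$ be the class of $t$ in $\Q[t]/(f)$. Then $\vartheta=(\zeta-r)/n$ satisfies $n\vartheta^3+3r\vartheta^2+c\vartheta+d=0$. Hence
$$\mathcal O=\Z+\Z\, n\vartheta+\Z\,(n\vartheta^2+3r\vartheta)$$
is a cubic ring. It contains $\Z[\zeta]$ with index $n$ and has discriminant $D=-\Delta/n^2$. The image of $\zeta$ in $\mathcal O/\Z$ is primitive, and the index form of $\mathcal O$, an integral binary cubic form of discriminant $D$, takes the value $\pm n$ there.

Projection identifies $\mathcal O/\Z$ with a lattice of covolume $\asymp|D|^{1/2}$ in the trace-zero plane of $\R^3$ or $\R\times\mathbb C$. In this plane $\zeta$ has length $O(X^2)$. The pair $(\mathcal O,\zeta)$ determines $A$, $B$ and $n$.

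\begin{lemma}\label{rings}
We have $N(\chi\otimes\chi)\ll X^\ve\big(X^{10}/L+X^{12}/(LK)\big)$.
\end{lemma}

\begin{proof}
The conditions $j\mid A$ and $j^2\mid B$ give $\rho_j=1$, so we may take $n=jk$. Then $h^2j\mid D$ and $D\ll Y:=X^{12}/(JK)^2$. Let $j_0$ be the greatest common divisor of $j$ and the content of the index form, so that $(hj_0)^2\mid D$.

Fix $h$, $j_0$ and $\mathcal O$. There are $O(X^\ve)$ choices for $j$, since $j\mid D$. As $j$ divides the value of the index form at $\zeta$, this point lies in one of $O(X^\ve)$ sublattices of index $j/j_0$. A plane lattice of covolume $V$ has $O(1+X^4/V)$ primitive vectors of length $O(X^2)$. So there are $\ll X^\ve(1+X^4j_0J^{-1}|D|^{-1/2})$ choices for $(j,\zeta)$. By \eqref{DH} and partial summation,
$$
N(\chi\otimes\chi)\ll X^\ve\sum_{h\sim H}\sum_{j_0<2J}\frac{1}{(hj_0)^2}\Big(Y+\frac{X^4Y^{1/2}j_0}{J}\Big)\ll X^\ve\Big(\frac YH+\frac{X^4Y^{1/2}}{HJ}\Big).\qedhere
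$$
\end{proof}

\begin{lemma}\label{thin}
Let $T\ge1$. Let $W$ be bounded and supported on pairs with $|A|\le3X^4$ and $|B|\le3X^6$ for which $|A|/X^4$ or $|B|/X^6$ is within $2/T$ of $1$. Then
$$N(W)\ll X^\ve\big(X^{12}K^{-2}+X^{11}K^{-3/2}+X^{10}K^{-1}T^{-1/3}\big).$$
\end{lemma}

\begin{proof}
Take $n=k$, and recover $(h,j)$ from $A$ in $O(X^\ve)$ ways. On the trace-zero plane, $A=-\frac12\mathrm{Tr}(\zeta^2)$ and $B=-\mathrm{Norm}(\zeta)$ are fixed forms without repeated factors. If $G$ is one of them, then $G\mp1$ does not vanish identically on any line. By compactness, its restriction to any line meeting a fixed disc has a coefficient $\gg1$. After rescaling by $X^2$, it follows that the permitted $\zeta$ on any line lie in $O(1)$ segments of length $O(X^2T^{-1/3})$.

Let $\lambda_1\le\lambda_2$ be the successive minima of $\mathcal O/\Z$, so that $\lambda_1\lambda_2\asymp|D|^{1/2}$. The line through the origin and a shortest vector contains two primitive points. All other lattice points of length $O(X^2)$ lie on $O(X^2/\lambda_2)$ lines parallel to it. So the number of $\zeta$ is
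$$\ll1+\frac{X^2}{\lambda_2}\Big(1+\frac{X^2T^{-1/3}}{\lambda_1}\Big)\ll1+\frac{X^2}{|D|^{1/4}}+\frac{X^4T^{-1/3}}{|D|^{1/2}}.$$
Now sum over the rings with $D\ll X^{12}/K^2$, using \eqref{DH}.
\end{proof}

The next bound is useful when $H$ is large.

\begin{lemma}\label{largeH}
We have $N(\chi\otimes\chi)\ll X^\ve\big(X^{10}/L+X^{10}/(HJ)^2+X^4K^2/H\big)$.
\end{lemma}

\begin{proof}
Let $n$ be odd, $(c,n)=1$ and $B_0\ge1$. We claim that the number of pairs of integers $|h|\le2H$, $|b|\le B_0$ with $h\equiv cb^2\bmod n^2$ is
\begin{equation}\label{parabola}
\ll HB_0n^{-2}+n^\ve(B_0/n+n).
\end{equation}
Indeed, choose majorants with compactly supported Fourier transforms and apply Poisson summation in both variables. This bounds the count by
$$\ll\frac{HB_0}{n^4}\sum_{s\ll n^2/H}\ \sum_{t\ll n^2/B_0}\Big|\sum_{b\bmod n^2}e\Big(\frac{scb^2+tb}{n^2}\Big)\Big|.$$
The Gauss sum vanishes unless $(s,n^2)\mid t$, and it has modulus at most $n(s,n^2)^{1/2}$. The terms with $s=0$ give the first term of \eqref{parabola}, and the others give the second.

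Now write $A=hjA'$, $k_1=(k,A')$ and $k=k_1n$. Since $\rho_{k_1}=1$, we have $B=hj^2k_1^2b$ with $0<|b|\le B_0:=X^6/(HJ^2k_1^2)$. From $n^2\mid\Delta$ we get
$$4hA'^3+27jk_1^4b^2\equiv0\bmod n^2,\qquad (A',n)=1.$$
For given $k_1$ there are $O(X^4K/(Hk_1^2))$ triples $(j,A',n)$, and $n\asymp K/k_1$. Apply \eqref{parabola} to each triple and sum over $k_1$.
\end{proof}

Replacing $X$ by $X^{1+\ve}$, we see that Lemmas \ref{rings} and \ref{largeH} also hold for $|\Gamma|\otimes|\Gamma|$.

\section{Application of Poisson summation}
For $1\le T\le X^5$, a \emph{$T$-weight} is a weight $W=v_1\otimes v_2$ with
$$v_i(x)=\psi_i(T_i(x-x_i)),\qquad |x_i|\le1,\qquad T_i\ge1,\qquad \max(T_1,T_2)=T,$$
where the $\psi_i$ belong to a fixed finite set of Schwartz functions. Then
\begin{equation}\label{vhat}
\hat v_i(\xi)=T_i^{-1}e(-x_i\xi)\hat\psi_i(\xi/T_i).
\end{equation}
In particular, $\Gamma\otimes\Gamma$ is a $1$-weight. Put $q:=6h$ and
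$$\theta(x,m):=\sum_{\substack{c,d\bmod 6\\ 3\nmid c,\ 2\nmid d}}e\Big(\frac{cx+dm}{6}\Big).$$

\begin{lemma}\label{poisson}
For any $T$-weight $W$,
\begin{equation}\label{dual}
N_{h,j,k}(W)-N^0_{h,j,k}(W)=\frac{X^6}{q^2j^2k}\sum_{m\ne0}\frac1{|m|}\,\hat v_2\Big(\frac{X^6m}{qj^2k^2}\Big)\sum_{u\in\Z}C(k;m,u)\,I(k;m,u),
\end{equation}
where
\begin{align}
C(k;m,u)&:=\sum_{\substack{x\bmod qm\\ m|3jx^2+u}}\theta(x,m)\,e\Big(\frac{k(jx^3+ux)}{qm^2}\Big),\nonumber\\
I(k;m,u)&:=\frac{X^4}{qjk}\int_\R\hat v_1\Big(\frac{X^4z}{qjk}\Big)e\Big(-\frac{k(jz^3+uz)}{qm^2}\Big)dz.\label{Idef}
\end{align}
\end{lemma}

\begin{proof}
In \eqref{param} let $r$ run over $qj\Z/qjk\Z$, which is a complete residue system modulo $k$. The conditions on $(A,B)$ then become $hj\mid c$, $3\nmid c$, $hj^2\mid d$ and $2\nmid d$. We apply Poisson summation to $c$ modulo $qj$ and to $d$ modulo $qj^2$. The map $(c,d)\mapsto(A,B)$ has Jacobian $k^3$, so
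$$
N_{h,j,k}(W)=\frac1{q^2j^3k^3}\sum_r\sum_{x,m\in\Z}\theta(x,m)\,\hat W\Big(\frac n{k^2},\frac\eta{k^2}\Big)\,e\Big(-\frac{3kr^2\xi+r^3\eta}{k^2}\Big),
$$
where $\xi=x/(qj)$, $\eta=m/(qj^2)$ and $n=k\xi+r\eta$. The terms with $m=0$ replace the sum over $d$ by an integral, and therefore add up to $N^0_{h,j,k}(W)$.

Let $m\ne0$. The summand is unchanged under $(r,x)\mapsto(r+qjk,x-qm)$. So we may instead let $x$ run modulo $qm$ and $r$ over all of $qj\Z$. The reciprocity step is the identity
$$-\frac{3kr^2\xi+r^3\eta}{k^2}=-\frac{n^3}{k^2\eta^2}+\frac{3r\xi^2}{\eta}+\frac{k\xi^3}{\eta^2}.$$
We now apply Poisson summation in $r$, with dual variable $l\in\Z$, and put $u=ml-3jx^2$ and $n=kz/(qj)$. The phase, including the new term $-rl/(qj)$, becomes
$$\frac{k(jx^3+ux)-k(jz^3+uz)}{qm^2},$$
and the measure $dr/(qj)$ becomes $k\,dz/(q|m|)$. Since $\hat W(s,t)=X^{10}\hat v_1(X^4s)\hat v_2(X^6t)$, this gives \eqref{dual}.
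\end{proof}

\section{Estimation of exponential sums and integrals}
The natural sizes of $m$ and $u$ are
$$M_1:=\frac{HJ^2K^2}{X^6}=\frac{LK}{X^6},\qquad U_1:=\frac{H^2J^3K^2}{X^8}.$$
A change of variables gives
$$
I(k;m,u)=\int_\R\hat v_1(\xi)e(-\beta\xi^3-\alpha\xi)\,d\xi,\qquad
\beta=\Big(\frac{qj^2k^2}{X^6m}\Big)^2\asymp\frac{M_1^2}{m^2},\qquad \frac{\alpha}{\beta}=\frac{X^8u}{q^2j^3k^2}\asymp\frac u{U_1}.
$$
Suppose that $\Xi:=|u|U_1^{-1}(T_1^2+m^2/M_1^2)^{-1}$ is large. Then $|\alpha|\gg\Xi$ and $|\alpha|/\beta\gg\Xi T_1^2$, so \eqref{vhat} and repeated integration by parts give $I\ll_N\Xi^{-N}$ for every $N$. Together with the decay of $\hat v_2$, this shows that, up to a negligible error, we may restrict \eqref{dual} to
\begin{equation}\label{ranges}
|m|\le X^\ve T_2M_1,\qquad |u|\le X^{3\ve}T^2U_1.
\end{equation}

\begin{lemma}\label{integral}
We have $I(k;m,0)\ll\min\big(1,T_1^{-1}(|m|/M_1)^{2/3}\big)$, and for $u\ne0$,
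$$I(k;m,u)\ll\frac{|m|}{M_1}\Big(\frac{U_1}{|u|}\Big)^{1/4}.$$
\end{lemma}

\begin{proof}
We use van der Corput's derivative tests \cite[Lemma 8.10]{IK}. For $u=0$, move $e(-x_1\xi)$ into the phase. The remaining amplitude has integral $O(1)$ and total variation $O(1/T_1)$, and the third derivative test gives the claim.

For $u\neq0$, the function $\hat v_1$ has total variation $O(1)$. So it suffices to show that the integral of $e(-\beta\xi^3-\alpha\xi)$ over any interval is $O(|\alpha\beta|^{-1/4})$. If $|\alpha|^3\le\beta$, this follows from the third derivative test. Otherwise use the first derivative test where $\xi^2\le|\alpha|/(6\beta)$, and the second derivative test elsewhere.
\end{proof}

We turn to $C(k;m,u)$. Replacing $x$ by $x+6my$, with $x$ modulo $6m$ and $y$ modulo $h$, we get
\begin{equation}\label{Csplit}
C(k;m,u)=\sum_{\substack{0\le x<6|m|\\ m|3jx^2+u}}\theta(x,m)\,e\Big(\frac{k\gamma}h\Big)\mathcal A(k),\qquad
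\mathcal A(k):=\sum_{y\bmod h}e\Big(\frac{kP(y)}{h}\Big),
\end{equation}
where
$$\gamma:=\frac{jx^3+ux}{6m^2},\qquad P(y):=36jmy^3+18jxy^2+\frac{3jx^2+u}{m}\,y.$$
For $(k,h)=1$, Weil's bound gives
\begin{equation}\label{weil}
\mathcal A(k)\ll X^\ve h^{1/2}(h,m)^{1/2}.
\end{equation}

Let $\kappa(m,u)$ be the number of terms in \eqref{Csplit}. Put $\lambda(n):=(j,n)s(n)$, where $s(n)^2$ is the largest square dividing $n$. Counting square roots modulo prime powers, we find
\begin{equation}\label{kappa}
\kappa(m,u)\ll X^\ve\lambda\big((m,u)\big).
\end{equation}
Also, $\sum_{e\ge1}\lambda(p^e)p^{-e}=2(j,p)/(p-1)$. Hence, for $Y\le X^{O(1)}$ and square-free $g$ coprime to $j$,
\begin{equation}\label{lambda}
\sum_{n\le Y,\ g|n}\frac{\lambda(n)}n\ll\frac{X^\ve}{g}.
\end{equation}
We shall often use the standard bound $\sum_{h\sim H}(h,n)\ll X^\ve H$, valid for $0<|n|\le X^{O(1)}$.

\section{Averaging over $k$ I}
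Let $W$ be a $T$-weight. Insert \eqref{dual}, restricted by \eqref{ranges}, into $E(W)$, and let $E_{j,u}$ be the contribution of a given pair $(j,u)$. Let $E^*_{j,u}$ be the same sum with each term $(h,k,m)$ replaced by its absolute value.

\begin{lemma}\label{single}
If $\sigma$ is admissible, then
\begin{align}
E^*_{j,0}&\ll X^{6+\ve}J^{-2}T^{-1},\label{zero}\\
\sum_{j\sim J}\sum_{u\ne0}E^*_{j,u}&\ll X^{-2+\ve}T^{3/2}H^{3/2}J^2K^2,\label{nonzero}\\
E_{j,u}&\ll X^{6+\ve}J^{-2}K^{-\sigma}T\qquad\text{for all } u.\label{mob}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{Csplit}--\eqref{lambda}, for each $u$,
$$\sum_{h\sim H}\sum_m\frac{1}{|m|}\max_{(k,h)=1}|C(k;m,u)|\ll X^\ve H^{3/2}.$$
Hence $E^*_{j,u}\ll X^{6+\ve}H^{-1/2}J^{-2}T_2^{-1}\max|I(k;m,u)|$. By Lemma \ref{integral} and \eqref{ranges}, the quantity $T_2^{-1}\max|I|$ is $\ll X^\ve/T$ for $u=0$, and $\ll X^\ve(U_1/|u|)^{1/4}$ for $u\ne0$. This gives \eqref{zero}. Summing over $j$ and $u$ gives \eqref{nonzero}.

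For \eqref{mob}, open $C$ and $I$ as in Lemma \ref{poisson}, and fix $h,m,x,z$. The phase is then linear in $k$. By \eqref{vhat}, the amplitude
$$k^{-2}\,\hat v_1\Big(\frac{X^4z}{qjk}\Big)\hat v_2\Big(\frac{X^6m}{qj^2k^2}\Big)$$
has supremum and total variation on $k\sim K$ of size
$$\ll \frac{T}{K^2T_1}\Big(1+\frac{X^4|z|}{T_1HJK}\Big)^{-2}.$$
By \eqref{coprime} and partial summation, the sum over $k$, integrated over $z$, is $\ll X^{-4+\ve}THJK^{-\sigma}$. There are $h\kappa(m,u)$ values of $x$, and the outer factor is $X^{10}/(q^3j^3|m|)$. Summing over $m$ and $h$ by \eqref{kappa} and \eqref{lambda} gives \eqref{mob}.
\end{proof}

\section{Averaging over $k$ II}
In this section $W=\Gamma\otimes\Gamma$, and we use no property of the coefficients $\mu(h)\mu(k)$ other than their size and support. Call $u\ne0$ \emph{split} if $-3ju$ is a square, that is, if $u=-3jt^2$ with $t\in\mathbb N$. Let $E'$ be the sum of $E_{j,u}$ over $j\sim J$ and split $u$, and let $E''$ be the sum over $j\sim J$ and the other $u\ne0$.

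\begin{lemma}\label{mean}
We have
\begin{align}
E'+E''&\ll X^{5+\ve}+X^{-2+\ve}L^2H^{-3/4}(1+H/K)^{1/2},\label{ma}\\
E'&\ll X^{5+\ve}+X^{2+\ve}H^{1/4}K(1+H/K)^{1/2},\label{mb}\\
E''&\ll X^{5+\ve}+X^{-8+\ve}L^3H^{1/4}.\label{mc}
\end{align}
\end{lemma}

The proof of \eqref{mc} uses the following result \cite[Theorem 1.1]{Na}. There are absolute constants $C,c_0$ with this property: if an elliptic curve $y^2=x^3+ax^2+bx+c$ over $\Q$ has a rational $2$-torsion point and $(1,a,b,c)$ has height $\mathcal H$, then for $Z\ge\max\{e^e,(e\mathcal H)^{c_0}\}$ it has at most $Z^{C/\log\log Z}$ rational points whose $x$-coordinate has height at most $Z$.

\begin{proof}
Fix $j$, numbers $1\le M\le X^\ve M_1$ and $1\le U\le X^\ve U_1$, and a set $\mathcal U$ of integers with $|u|\sim U$. Let $\bd=(m,x,u)$ run over the triples in \eqref{Csplit} with $|m|\sim M$ and $u\in\mathcal U$. Their contribution is
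$$
\mathcal E=\sum_{h,k}\mu(h)\mu(k)\sum_\bd\theta(x,m)\Phi(k)\mathcal A(k)e\Big(\frac{k\gamma}h\Big),\qquad
\Phi(k):=\frac{X^6I(k;m,u)}{q^2j^2k|m|}\,\hat\Gamma\Big(\frac{X^6m}{qj^2k^2}\Big).
$$
By Lemma \ref{integral}, for real $k\asymp K$ we have
$$\Phi(k)\ll\Phi_0:=\frac{X^6}{H^2J^2KM_1}\Big(\frac{U_1}U\Big)^{1/4}.$$
We apply the Cauchy--Schwarz inequality in $(h,k)$. We keep $h$ square-free and coprime to $6j$, and extend the sum to all $k$ coprime to $h$, with a smooth majorant $\omega(k/K)$ supported on $k\asymp K$. Expanding the square leads to pairs $\bd,\bd'$. A prime will mark the quantities attached to $\bd'$. Call the pair \emph{diagonal} if $u^3m'^4=u'^3m^4$.

\smallskip
\emph{Step 1: diagonal pairs.} For such a pair,
$$(|m|,|m'|,u,u')=(b^3m_0,\,b'^3m_0,\,b^4u_0,\,b'^4u_0)$$
with coprime positive integers $b\asymp b'$. By \eqref{kappa}, $\kappa(m,u)\ll X^\ve(j,b)b^2\lambda((m_0,u_0))$, and similarly for $\kappa(m',u')$. By \eqref{lambda}, the number of diagonal pairs is therefore
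$$\ll X^\ve\sum_{b\asymp b'}(j,b)(j,b')\,b^4\cdot\frac{MU}{b^7}\sum_{d\le 2M}\frac{\lambda(d)^2}{d^2}\ll X^\ve MU.$$
By \eqref{weil}, each contributes $\ll X^\ve H^2K\Phi_0^2$ after summation over $h$ and $k$.

\smallskip
\emph{Step 2: the other pairs.} Poisson summation modulo $h$ turns the sum over $k$ into
\begin{equation}\label{ksum}
\frac1h\sum_{a\in\Z}\mathcal B(a)\int_\R\omega\Big(\frac kK\Big)\Phi(k)\overline{\Phi'(k)}\,e\Big(\frac{k(\gamma-\gamma'-a)}h\Big)dk.
\end{equation}
Here $\mathcal B(a)=\prod_{p|h}p(n_p-p)$, where $n_p$ is the number of solutions of $P(y)-P'(y')+a=0$ in $\mathbb F_p^2$.

In \eqref{Idef} only $|z|\le X^{\ve-4}HJK$ matters, and there
$$\frac{jz^3+uz}{m^2}\ll X^\ve\Lambda,\qquad \Lambda:=\frac HK\Big(\frac{M_1}M\Big)^2.$$
Since $\Lambda/H\gg X^{-\ve}/K$, integration by parts in $k$ allows us to restrict \eqref{ksum} to
\begin{equation}\label{close}
|\gamma-\gamma'-a|\le X^\ve\Lambda.
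\end{equation}

Put $n:=mm'(u^3m'^4-u'^3m^4)\ne0$, and let $g$ be the product of the primes which divide $(m,m',u,u')$ but not $j$. Let $p\mid h$, and suppose first that $p\nmid n$. If the cubic curve $P(y)-P'(y')+a=0$ were reducible over $\overline{\mathbb F}_p$, it would contain a line. Then $P+a$ and $P'$ would differ by an affine change of variable and would have the same critical values. But the squared difference of the critical values of $P$ is $-4u^3/(243jm^4)$, so this contradicts $p\nmid n$. Hence $n_p=p+O(p^{1/2})$ by Weil's theorem. If $p\mid n$, then $n_p\le3p$ unless the polynomial vanishes identically modulo $p$, and this forces $p\mid g$. Thus
$$\mathcal B(a)\ll X^\ve h^{3/2}(h,n)^{1/2}(h,g)\le X^\ve h^{3/2}(h,n)g^{1/2}.$$

Let $\Pi$ be the sum of $g^{1/2}$ over all triples $(\bd,\bd',a)$ which are not diagonal and satisfy \eqref{close}. Summing over $h$ and including Step 1, we obtain
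$$|\mathcal E|^2\ll X^\ve HK^2\Phi_0^2\big(H^2MU+H^{3/2}\Pi\big)+1.$$
Since $U_1/M_1=HJ/X^2$, it follows that
\begin{equation}\label{cauchy}
J\mathcal E\ll X^{5+\ve}+\frac{X^{6+\ve}}{H^{3/4}JM_1}\Big(\frac{U_1}U\Big)^{1/4}\Pi^{1/2}.
\end{equation}
The factor $J$ on the left accounts for the summation over $j$.

\smallskip
\emph{Step 3: a first bound for $\Pi$.} Each pair allows $O(X^\ve(1+\Lambda))$ values of $a$. By \eqref{kappa} and \eqref{lambda},
$$\Pi\ll X^\ve(1+\Lambda)|\mathcal U|^2\sum_gg^{1/2}\Big(\frac Mg\Big)^2\ll X^\ve M_1^2|\mathcal U|^2\Big(1+\frac HK\Big).$$
Insert this into \eqref{cauchy} and sum over dyadic $M$ and $U$. The bound $|\mathcal U|\ll U$ gives \eqref{ma}. For split $u$ we have $|\mathcal U|\ll(U/J)^{1/2}$, and $(U_1/J)^{1/2}=HJK/X^4$. This gives \eqref{mb}.

\smallskip
\emph{Step 4: close pairs and elliptic curves.} Suppose that $\mathcal U$ has no split element. We claim that
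\begin{equation}\label{Pi}
\Pi\ll X^\ve U^2U_1^3.
\end{equation}
Given a triple counted by $\Pi$, define the integers
$$F:=6m^2\gamma,\qquad F':=6m'^2(\gamma'+a),\qquad y:=Fm'^2-F'm^2.$$
The identity
$$27j(jx^3+ux)^2+4u^3=(3jx^2+u)^2(3jx^2+4u)$$
shows that $G:=(27jF^2+4u^3)/m^2$ and $G':=(27jF'^2+4u'^3)/m'^2$ are integers. With
$$w:=m'^2G+m^2G'-54jFF'\in\Z,$$
we have
\begin{equation}\label{quartic}
27jy^2=-4u'^3m^4+wm^2m'^2-4u^3m'^4.
\end{equation}
By \eqref{close}, $y\ll X^\ve\Lambda M^4$. Since $J\Lambda^2M^4=U_1^3$, equation \eqref{quartic} gives $w\ll X^\ve U_1^3$.

We must have $w^2\ne64u^3u'^3$. Otherwise \eqref{quartic} reads
$$-3ju'(12u'y)^2=(8u'^3m^2-wm'^2)^2.$$
As $u'$ is not split, both sides vanish. Squaring $8u'^3m^2=wm'^2$ then shows that the pair is diagonal, which is excluded.

Now fix $u,u',w$, and put $b:=-108ju'^3$ and $b':=-108ju^3$. By \eqref{quartic},
$$(s,t)=\Big(\frac{bm^2}{m'^2},\ \frac{27jbmy}{m'^3}\Big)$$
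is a rational point on the curve
$$t^2=s^3+27jw\,s^2+bb's.$$
This curve is non-singular, because $bb'\ne0$ and $w^2\ne64u^3u'^3$, and $(0,0)$ is a rational $2$-torsion point on it. The curve and the point both have height $X^{O(1)}$. By Naccarato's theorem there are $O(X^\ve)$ possibilities for $m/m'$.

Modulo $(m,m')^2$ we have
$$w^2\equiv4(27jF^2)(27jF'^2)\equiv64u^3u'^3.$$
So $(m,m')^2$ divides the non-zero integer $w^2-64u^3u'^3$, and there are $O(X^\ve)$ possibilities for $m$ and $m'$. By \eqref{kappa} there are then $\ll X^\ve\lambda(|u|)\lambda(|u'|)$ choices for $x,x'$. Finally, \eqref{quartic} determines $y$ up to sign, and $y$ determines $a$. Summing over $w,u,u'$ by \eqref{lambda}, we get
$$\Pi\ll X^\ve U_1^3\sum_gg^{1/2}\Big(\frac Ug\Big)^2,$$
which proves \eqref{Pi}. The last term of \eqref{cauchy} is therefore
$$\ll\frac{X^{6+\ve}U_1^{5/2}}{H^{3/4}JM_1}=X^{-8+\ve}H^{13/4}J^{9/2}K^3\le X^{-8+\ve}L^3H^{1/4},$$
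and \eqref{mc} follows.
\end{proof}

\section{Proof of Theorem \ref{smooth}}
Put $\delta:=2\sigma/(1+\sigma)$, so that $\delta\le2/5$, $\delta\le2\sigma$ and $\sigma(2-\delta)=\delta$. By \eqref{split} and Lemma \ref{mainterm}, it suffices to show that $E(\Gamma\otimes\Gamma)\ll X^{6-\delta+\ve}$ in each block. We omit factors $X^\ve$ from the bounds below.

By \eqref{smallK} we may assume that $K>X^{2-\delta}$, and by \eqref{ranges} that $M_1\ge X^{-\ve}$. By \eqref{mob}, the terms with $u=0$ contribute $\ll X^6K^{-\sigma}\le X^{6-\delta}$. We distinguish three cases.

\smallskip
\emph{Case 1: $L\ge X^{4+\delta}$.} By \eqref{N0} and Lemma \ref{rings}, we are done unless $LK<X^{6+\delta}$, and this implies $K<X^2$. Since $X^{10}/(HJ)^2=X^4K^2/(HM_1)$, Lemma \ref{largeH} allows us to assume also that $H<K^2X^{\delta-2}<X^{2+\delta}$. By \eqref{nonzero}, the terms with $u\ne0$ then contribute
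$$\ll X^{-2}H^{1/2}LK\le X^{5+3\delta/2}\le X^{6-\delta}.$$

\emph{Case 2: $L<X^{4+\delta}$ and $H\ge X^{4\delta}$.} By \eqref{ma},
$$E'+E''\ll X^5+X^{-2}L^2\big(H^{-3/4}+H^{-1/4}K^{-1/2}\big)\ll X^{6-\delta}+X^{5+3\delta/2}\ll X^{6-\delta}.$$

\emph{Case 3: $L<X^{4+\delta}$ and $H<X^{4\delta}$.} Here $H\le K$. By \eqref{mc}, $E''\ll X^5+X^{4+4\delta}\ll X^{6-\delta}$. If $H\ge X^{3\delta}$, then \eqref{mb} gives
$$E'\ll X^5+X^2LH^{-3/4}\ll X^{6-\delta}.$$
If $H<X^{3\delta}$, we apply \eqref{mob} to each of the $\ll HJK/X^4$ split values of $u$. This gives
$$E'\ll X^2HK^{1-\sigma}\le X^2H^\sigma L^{1-\sigma}\le X^{6+\delta-2\sigma(2-\delta)}=X^{6-\delta}.$$
The proof is complete. \qed

\section{Proof of Theorem \ref{sharp}}
Put $\delta:=\sigma/30$. We show that
\begin{equation}\label{goal}
E(\chi\otimes\chi)\ll X^{6-\delta+\ve}
\end{equation}
in each block. By \eqref{split} and Lemma \ref{mainterm}, this proves (ii), and its case $\sigma=0$ proves the estimate in (i). We again omit factors $X^\ve$. By \eqref{smallK}, \eqref{N0} and Lemma \ref{rings}, we may assume that
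$$K>X^{2-\delta}\qquad\text{and}\qquad L\le X^{4+2\delta}.$$

Fix a smooth non-increasing function $\phi$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For a power of two $T\ge1$, put
$$\phi_T(x):=\phi(T(|x|-1)),\qquad \phi^\flat(x):=\phi_1(T(x-1))+\phi_1(T(x+1)).$$
With $\psi(y):=\phi(2y)-\phi(y)$ we have $\phi_{2t}(x)-\phi_t(x)=\psi(t(x-1))+\psi(-t(x+1))$. By telescoping, $\phi_T\otimes\phi_T$ is a sum of $O(\log^22T)$ weights, each a $t$-weight for some $t\le T$. Moreover,
$$0\le\phi_T\otimes\phi_T-\chi\otimes\chi\le W^\flat:=\phi^\flat\otimes\phi_1+\phi_1\otimes\phi^\flat,$$
and $W^\flat$ is a sum of four $T$-weights. Therefore
\begin{equation}\label{sandwich}
|E(\chi\otimes\chi)|\le|E(\phi_T\otimes\phi_T)|+N(W^\flat)+N^0(W^\flat).
\end{equation}
The argument for \eqref{N0} gives
\begin{equation}\label{N0flat}
N^0(W^\flat)\ll\frac{X^{10}}{TL}+\frac{X^6}L.
\end{equation}
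We choose $T$ according to the block.

\smallskip
\emph{Case 1: $K\le X^{4-11\delta}$.} Take $T\asymp X^{4+3\delta}/L$, so that $T\gg X^\delta$. Then \eqref{N0flat} is $\ll X^{6-\delta}$. We apply Lemma \ref{single} to $E(\phi_T\otimes\phi_T)$ and to $N(W^\flat)-N^0(W^\flat)$. In both, by \eqref{nonzero}, the terms with $u\ne0$ contribute
$$\ll X^{-2}T^{3/2}H^{3/2}J^2K^2\ll X^{4+9\delta/2}K^{1/2}\le X^{6-\delta}.$$
For $W^\flat$, the terms with $u=0$ contribute $\ll X^6/T\ll X^{6-\delta}$ by \eqref{zero}. For a $t$-weight occurring in $\phi_T\otimes\phi_T$, \eqref{zero} and \eqref{mob} show that they contribute
$$\ll X^6\min(t^{-1},tK^{-\sigma})\le X^6K^{-\sigma/2}\le X^{6-\delta}.$$

\emph{Case 2: $K>X^{4-11\delta}$.} Take $T\asymp X^{36\delta}$. By Lemma \ref{thin}, \eqref{N0flat} and $\delta\le1/120$,
$$N(W^\flat)+N^0(W^\flat)\ll X^{4+22\delta}+X^{5+33\delta/2}+X^{6-\delta}\ll X^{6-\delta}.$$
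Since $U_1\le L^2/X^8\le X^{4\delta}$, only $\ll T^2X^{4\delta}$ values of $u$ satisfy \eqref{ranges}. So \eqref{mob} gives
$$E(\phi_T\otimes\phi_T)\ll T^3X^{6+4\delta}K^{-\sigma}\ll X^{6+112\delta-\sigma(4-11\delta)}\le X^{6-\delta},$$
because $113\delta+11\sigma\delta\le120\delta=4\sigma$. In view of \eqref{sandwich}, this proves \eqref{goal}.

\smallskip
It remains to prove the last assertion of (i). Let $A$ be a large prime and $X=A^{1/4}$. There are $X^6+O(1)$ odd $B$ with $|B|\le X^6$, and for these neither $4$ nor $9$ divides $\Delta_{A,B}$. A prime $p\ne A$ with $5\le p\le6X^6$ satisfies $p^2\mid\Delta_{A,B}$ for at most $2(X^6/p^2+1)$ of them. The prime $p=A$ does so for $O(X^2)$ of them, and larger primes cannot occur. Since $2\sum_{p\ge5}p^{-2}<1/2$ and $\pi(6X^6)=o(X^6)$, the function $S$ jumps by at least $(1/2-o(1))X^6$ at $X$. As the main term is continuous, the error term is not $o(X^6)$. \qed

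\end{document}
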